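\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\T{\mathbb{T}}
\def\Tp{\mathbb{T}'}
\def\PA{\mathsf{PA}}
\def\ZFC{\mathsf{ZFC}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\tp}{tp}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[lemma]{Example}

\title[Recovering arithmetic and set theory]{Recovering arithmetic and set theory from their categories of models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete extension of Peano arithmetic or of $\ZFC$ is determined up to Morita equivalence, among all countable first-order theories, by its abstract category of models and elementary embeddings. For arithmetic a single automorphism group suffices. In particular, two countable arithmetically saturated models of Peano arithmetic are isomorphic if and only if their automorphism groups are isomorphic as abstract groups.
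\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In \cite{Tsem} Tsementzis shows that two coherent theories are Morita equivalent, in the syntactic sense of Barrett and Halvorson \cite{BH}, exactly when their categories of models are equivalent naturally in every Grothendieck topos. Behind this result lies the question of how much of a theory can be recovered from its category of models. The hypothesis, however, involves far more than one category. The duality theorems of Makkai \cite{Makkai} and of Awodey and Forssell \cite{AF} use only ordinary models, but equip them with ultraproducts or with a topology. Some extra structure is needed in general. Theories with equivalent categories of models need not be Morita equivalent \cite{BH}, even if they are complete and have finite signatures \cite{AMNS}. The main positive result, due to Lascar \cite{Lascar82}, concerns $\aleph_0$-categorical theories satisfying a finiteness condition.

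In this paper we prove that no extra structure is needed for arithmetic or for set theory. Let $\T$ be a complete extension of $\PA$ or of $\ZFC$, and let $\Tp$ be any countable first-order theory. Then \emph{every equivalence between the categories of models of $\T$ and $\Tp$ is induced by a Morita equivalence} (Theorems \ref{main} and \ref{mainset}). The morphisms here are the elementary embeddings, and the equivalence is not assumed to respect underlying sets or ultraproducts.

For arithmetic the proof uses only the automorphisms of one model, and so it also settles the reconstruction problem for arithmetically saturated models of $\PA$. Suppose that $M$ and $M'$ are two such countable models and that $\Aut(M)\cong\Aut(M')$. Using Lascar's small index theorem \cite{Lascar94}, Kossak and Schmerl \cite{KS} proved that $M\cong M'$ provided $\Th(M)=\Th(M')$. This left the question whether the group determines the theory. Nurkhaidarov \cite{Nur} separated four theories, and Schmerl \cite{Schmerl} proved that the Turing jumps of $\Th(M)$ and $\Th(M')$ are equivalent, which is the strongest earlier result known to us. We prove that \emph{$M$ and $M'$ are always isomorphic, by an isomorphism which induces the given isomorphism of groups} (Theorem \ref{countable}). The same holds for saturated models of a given uncountable cardinality (Theorem \ref{saturated}), among which Nurkhaidarov and Schmerl \cite{NS} had found continuum many with non-isomorphic groups. These are counterparts for arithmetic of the reconstruction theorem of Coquand, Ahlbrandt and Ziegler \cite{AZ} for $\aleph_0$-categorical structures.

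The difficulty is that a category or a group sees complete types, which are orbits, but does not see formulas. We overcome it by expressing each formula in terms of finitely many complete types. The construction resembles a secret sharing scheme and rests on the Graham--Rothschild theorem. Ramsey theorems already play a part in \cite{NS,Schmerl}. The idea of presenting arbitrary elements by pairs of elements of fixed types is borrowed from the group chunk theorems of Weil and Hrushovski.

\vspace{0.3cm}

\emph{Outline of the Paper.} Section \ref{prelim} fixes conventions and recalls the results we use. In Section \ref{pairs} we reduce an equivalence of categories to a pair of actions of one group. Section \ref{sharing} contains the combinatorial construction, and Section \ref{tomorita} uses it to produce a Morita equivalence. Section \ref{groups} treats automorphism groups, and Section \ref{gen} treats set theory and incomplete theories. We draw some consequences in Section \ref{appimp}.

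\section{Preliminaries}\label{prelim}

All theories are classical and first-order, over countable and possibly many-sorted signatures. We write $\Mod(\T)$ for the category of models of $\T$ and elementary embeddings. ``Definable'' means definable without parameters unless we say otherwise, and definable sets may lie in imaginary sorts.

Let $M$ be a one-sorted structure with at least two definable elements. By a \emph{bi-interpretation} of $M$ with $M'$ we mean a bijection $\iota$ from $M$ onto a definable set $D$ of $M'$ with the following two properties. A relation on $M$ is definable if and only if its image under $\iota$ is definable in $M'$, and each sort of $M'$ is covered by the images of finitely many definable partial functions on $D$. Such a map identifies the pretoposes of definable sets of $M$ and $M'$. Their theories are then Morita equivalent by \cite{Tsem}, and $N'\mapsto D(N')$ is an equivalence between their categories of models.

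A \emph{Peano theory} is a complete one-sorted extension of $\PA$, possibly in a larger signature, which contains induction for all of its formulas. We need two facts about such theories. The first is the existence of an unbounded definable type.

\begin{lemma}[Gaifman \cite{Gaifman}]\label{deftype}
Let $M$ be a model of a Peano theory. To each formula $\phi(x,n)$ one can assign a formula $d\phi(x)$ so that the following holds. Given finitely many formulas $\phi_j$ and tuples $b_j$ from $M$, there are arbitrarily large $n\in M$ such that $M\models\phi_j(b_j,n)\leftrightarrow d\phi_j(b_j)$ for all $j$.
\end{lemma}

A surjection $\rho$ between finite linear orders is \emph{rigid} if the map $x\mapsto\min\rho^{-1}(x)$ is increasing. Rigid surjections are closed under composition. We write $[n]=\{0,\dots,n-1\}$.

\begin{lemma}[Graham and Rothschild \cite{GR}]\label{GRthm}
For all positive $k\leq m$ and $l$ there is $n$ with the following property. For every $l$-colouring of the rigid surjections $[n]\to[k]$ there is a rigid surjection $\rho\colon[n]\to[m]$ such that the maps $\tau\rho$, for $\tau\colon[m]\to[k]$ a rigid surjection, all have the same colour.
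\end{lemma}

The usual proofs are finitary (see also \cite{Shelah}), and the statement is a theorem of $\PA$. Applying it repeatedly, we can treat several colourings, with different values of $k$, at once.

We will work with structures of two kinds, each with its own notion of a \emph{small} tuple.
\begin{itemize}
\item[(S)] $M$ is $\kappa$-saturated and strongly $\kappa$-homogeneous for a fixed uncountable $\kappa$. Small means of length less than $\kappa$.
\item[(A)] $M$ is a countable arithmetically saturated model of $\PA$ in the usual signature. That is, $M$ realizes every finitely satisfiable set of formulas, with finitely many variables and parameters, which is arithmetical in the type of some finite tuple. Small means finite.
\end{itemize}
A set of small tuples is \emph{type-definable} if it is defined by a set of formulas. In case (A) we require this set of formulas to be arithmetical in the type of a finite tuple. A subset of a type-definable set is \emph{relatively definable} if it is cut out by one formula. Write $G=\Aut(M)$ and $G_a$ for the stabilizer of a tuple $a$. The following standard consequences of saturation hold in both cases.
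\begin{itemize}
\item[(C1)] Small tuples have the same type if and only if they lie in the same $G$-orbit. An element fixed by $G_a$, with $a$ small, is definable from $a$.
\item[(C2)] Type-definable sets are closed under finite products, finite intersections, projections and images under definable functions.
\item[(C3)] Disjoint type-definable sets are separated by a formula. A universal statement true of a type-definable set is true of a definable superset. In particular, a function with type-definable graph and values in one sort is the restriction of a definable partial function.
\end{itemize}
An \emph{orbit} will always be an orbit of small tuples, and we identify it with the corresponding complete type.

\section{Categorical equivalence and matched pairs}\label{pairs}

\begin{defin}
A \textbf{matched pair} consists of structures $M$ and $M'$, both of kind (S) for the same $\kappa$ or both of kind (A), and an identification $G=\Aut(M)=\Aut(M')$ with the following property. For every small tuple $a$ in either structure there is a small tuple $b$ in the other with $G_b\leq G_a$.
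\end{defin}

In other words, every orbit on either side is the image of an orbit on the other side under an equivariant map. We call the latter orbit, together with this map, a \emph{cover} of the former.

\begin{prop}\label{catpair}
Let $\T$ be complete and let $F\colon\Mod(\T)\to\Mod(\Tp)$ be an equivalence. Let $M\models\T$ be of kind \textup{(S)} with $\kappa=\aleph_1$, and let $M'=F(M)$. Then $\Tp$ is complete and $F$ makes $(M,M')$ a matched pair. Moreover, there is an inclusion-preserving bijection $N\mapsto N'$ between the countable elementary submodels of $M$ and those of $M'$ such that $G_N=G_{N'}$.
\end{prop}

\begin{proof}
The countable models are the $\aleph_1$-presentable objects, so $F$ preserves and reflects countability. Every countable model of $\T$ embeds in $M$, and any two of its embeddings differ by an automorphism. The same is therefore true of $\Tp$ and $M'$. In particular $\Tp$ is complete.

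It follows that every countable elementary extension of a countable $N'\prec M'$ embeds in $M'$ over $N'$, so $M'$ is $\aleph_1$-saturated. An elementary map between countable subsets of $M'$ extends to an embedding of a countable elementary submodel, and hence to an automorphism. Thus $M'$ is of kind (S).

Given an inclusion $i\colon N\to M$, let $N'$ be the image of $F(i)$. Since $gi=i$ if and only if $F(g)F(i)=F(i)$, the pointwise stabilizers of $N$ and $N'$ agree.
\end{proof}

\section{Formulas to types}\label{sharing}

In this section $M$ is of kind (S) or (A). If $\Delta$ is a finite set of formulas and $v$ is a tuple of variables, a \emph{$\Delta$-type} of $v$ assigns truth values to those formulas of $\Delta$ whose free variables lie in $v$. We begin with a compactness principle that will be used three times.

\begin{lemma}[``Uniform witnesses'']\label{uniform}
Let $\Pi(z)$ be a non-empty type-definable set, let $\Xi(z,w)$ be the set of formulas defining a type-definable set, and let $v_0,\dots,v_k$ be subtuples of $zw$. Suppose that for all finite $\Xi_0\subseteq\Xi$ and all finite $\Delta$ there are $\Delta$-types $t_0,\dots,t_k$ such that
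\[
\text{for every $z\in\Pi$ there is $w$ with $\Xi_0(z,w)$ and $v_i\models t_i$ for all $i$.}\tag{$*$}
\]
Then there are complete types $t_0,\dots,t_k$ for which $(*)$ holds with $\Xi$ in place of $\Xi_0$.
\end{lemma}

\begin{proof}
For each pair $(\Xi_0,\Delta)$ the solutions $(t_0,\dots,t_k)$ of $(*)$ form a non-empty finite set. These sets form an inverse system under restriction. Choose a point of the inverse limit. For each $z\in\Pi$ the resulting conditions on $w$ are finitely satisfiable, which suffices in case (S).

In case (A), let $b$ be a finite tuple such that the definitions of $\Pi$ and $\Xi$ are arithmetical in $\tp(b)$. By (C3), condition $(*)$ says that some finite part of the definition of $\Pi$ implies a given formula in $M$. It is therefore arithmetical in $\tp(b)$. Along a cofinal sequence of pairs $(\Xi_0,\Delta)$ the solutions form an infinite finitely branching tree which is arithmetical in $\tp(b)$. So is its leftmost infinite branch. We choose this branch and apply arithmetical saturation.
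\end{proof}

For the rest of the section $\Th(M)$ is a Peano theory. If $a$ codes a non-empty finite sequence, let $a\cdot c$ be its entry in position $c$, or its first entry if there is no such position. If $a$ is a tuple of codes, $a\cdot c$ is computed coordinatewise.

The next lemma presents a solution $(x_1,\dots,x_k)$ of a formula as a column, in position $c$, of a table with rows $a_1,\dots,a_k$. The type of the table reveals nothing about the solution. The type of the $i$-th row together with the position reveals only the type of $x_i$.

\begin{lemma}[``Sharing a solution'']\label{finite}
Let $\theta(x_1,\dots,x_k)$ be a satisfiable formula, where each $x_i$ is a finite tuple, and let $\Delta$ be finite. For each solution $(x_1,\dots,x_k)$ of $\theta$ one can choose $a_1,\dots,a_k,c$ so that:
\begin{enumerate}
\item $a_i\cdot c=x_i$ for all $i$;
\item $M\models\forall c'\,\theta(a_1\cdot c',\dots,a_k\cdot c')$;
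\item $\tp_\Delta(a_1,\dots,a_k)$ does not depend on the solution;
\item $\tp_\Delta(a_i,c)$ depends only on $\tp(x_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue inside $M$. Let $n$ be large enough that the set $E$ of solutions of $\theta$ with all entries at most $n$ is non-empty, and order $E$ lexicographically. Let $E_i=\{e_i : e\in E\}$, ordered by first occurrence, so that the projection $E\to E_i$ is rigid. Let $E+E$ consist of two consecutive copies of $E$, and let $E_i+\{*\}$ be $E_i$ with a new last element.

Given a rigid surjection $\sigma\colon[L]\to E_i+\{*\}$ and $x\in E_i$, replace every value $*$ of $\sigma$ by $x$. The result is a sequence of tuples, which we regard as a tuple $a_{\sigma,x}$ of sequences of length $L$. Put $c_\sigma=\min\sigma^{-1}(*)$, and colour $\sigma$ by the function
\[
E_i\ni x\longmapsto\tp_\Delta(a_{\sigma,x},c_\sigma).
\]
The number of possible colours does not depend on $L$. By Lemma \ref{GRthm} there are $L$ and a rigid surjection $\rho\colon[L]\to E+E$ such that, for each $i$, all the maps $\tau\rho$ with $\tau\colon E+E\to E_i+\{*\}$ a rigid surjection have the same colour $\chi_i$. Take the pair $(L,\rho)$ with least code.

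Let $a_i$ be the composite of $\rho$ with the map $E+E\to E_i$ which is the projection on both copies. Then (2) holds. For $e\in E$ let $e^+$ be its second copy and let $c(e)=\min\rho^{-1}(e^+)$, so that $a_i\cdot c(e)=e_i$.

Define $\tau\colon E+E\to E_i+\{*\}$ by sending $e^+$ to $*$ and projecting every other element. All the values in $E_i$ are first taken, in order, on the first copy of $E$, so $\tau$ is a rigid surjection. For $\sigma=\tau\rho$ we have $a_{\sigma,e_i}=a_i$ and $c_\sigma=c(e)$. Hence
\[
\tp_\Delta(a_i,c(e))=\chi_i(e_i).
\]

Both $a_i$ and $\chi_i$ are definable from $n$. Apply Lemma \ref{deftype} to the finitely many formulas in $x$ and $n$ which express $\chi_i(x)=t$ or $\tp_\Delta(a_1,\dots,a_k)=t$, for $t$ a $\Delta$-type. Given a solution $e=(x_1,\dots,x_k)$, we obtain $n$ above all its entries such that $\chi_i(x_i)$ is determined by the values of fixed formulas at $x_i$, and $\tp_\Delta(a_1,\dots,a_k)$ is determined by fixed sentences. For this $n$ the tuples $a_i$ and the element $c(e)$ are as required.
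\end{proof}

\begin{prop}\label{share}
Let $p_1,\dots,p_k$ be orbits and let $\theta$ be a formula with a solution in $p_1\times\dots\times p_k$. There are orbits $s(a_1,\dots,a_k)$ and $r_i(a_i,c)$ such that, for $(x_1,\dots,x_k)\in p_1\times\dots\times p_k$,
\[
\theta(x_1,\dots,x_k)\iff\exists a_1\dots a_k\,c\;\Big(s(a_1,\dots,a_k)\wedge\bigwedge_i\big(r_i(a_i,c)\wedge a_i\cdot c=x_i\big)\Big).
\]
\end{prop}

\begin{proof}
Let $\Pi$ be the set of solutions of $\theta$ in $p_1\times\dots\times p_k$, and let $\Xi$ consist of conditions (1) and (2) of Lemma \ref{finite}. Apply Lemma \ref{uniform} to the subtuples $(a_1,\dots,a_k)$ and $(a_i,c)$. Finitely many formulas mention only finitely many coordinates, so its hypothesis is supplied by Lemma \ref{finite}. This gives the implication from left to right. The converse holds because $s$ contains the formula in (2).
\end{proof}

\begin{prop}\label{cover}
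There are orbits $A$ and $C$ of single elements such that every element of $M$ has the form $a\cdot c$ with $a\in A$ and $c\in C$.
\end{prop}

\begin{proof}
Apply Lemma \ref{finite} with $k=2$ to the formula $x_1=x_1\wedge x_2=0$. By (3), and by (4) with $i=2$, neither $\tp_\Delta(a_1)$ nor $\tp_\Delta(c)$ depends on $x_1$. Now apply Lemma \ref{uniform}, with $\Pi$ the set of all solutions, to the two subtuples $a_1$ and $c$.
\end{proof}

\section{Matched pairs to Morita equivalences}\label{tomorita}

Fix a matched pair $(M,M')$. Our plan is as follows. We first carry the equivalence of Proposition \ref{share} over to $M'$. This yields a type-definable copy of $M$ in $M'$, and we then show that the copy is definable.

\begin{prop}[``Transfer of formulas'']\label{key}
Suppose that $\Th(M)$ is a Peano theory. Let $q_1,\dots,q_k$ be orbits of $M'$ and let $f_i\colon q_i\to M$ be equivariant maps. Then for every formula $\theta$ the set
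\[
R=\{(y_1,\dots,y_k) : M\models\theta(f_1(y_1),\dots,f_k(y_k))\}
\]
is relatively definable in $q_1\times\dots\times q_k$.
\end{prop}

\begin{proof}
It suffices to show that $R$ is type-definable, since the same then holds for its complement and (C3) applies. We may assume that $R\neq\varnothing$. Choose covers $g_i\colon p_i\to q_i$ in $M$. After adding a coordinate to $p_i$ we may assume that $f_ig_i$ is the first projection. Regard $\theta$ as a formula in these first coordinates, and let $s,r_1,\dots,r_k$ be given by Proposition \ref{share}. Note that $a_i\cdot c\in p_i$ whenever $(a_i,c)\in r_i$.

Let $A_i$ and $C$ be the orbits of $a_i$ and $c$ determined by these types. Choosing covers twice gives equivariant maps
\[
A_i^+\to A_i'\to A_i,\qquad C^+\to C'\to C,
\]
where the middle terms are orbits of $M'$ and the outer terms are orbits of $M$. Adding coordinates again, we may write elements of $A_i^+$ and $C^+$ as $a_i^+=(a_i,b_i)$ and $c^+=(c,d)$, the composite maps being the projections.

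We claim that there are orbits $s^+$ and $r_i^+$ such that every $(a_1,\dots,a_k,c)$ satisfying $s$ and all the $r_i$ has lifts $a_i^+\in A_i^+$ and $c^+\in C^+$ with
\[
(a_1^+,\dots,a_k^+)\in s^+,\qquad(a_i^+,c^+)\in r_i^+.
\]
By Lemma \ref{uniform} we need only satisfy finite parts of the types $A_i^+$ and $C^+$. Taking least witnesses, we can do so with $b_i$ a fixed definable function of $a_i$, and $d$ a fixed definable function of $c$. The types of $(a_1^+,\dots,a_k^+)$ and $(a_i^+,c^+)$ are then determined by $s$ and $r_i$. This proves the claim.

Write $a_i'\in A_i'$ and $c'\in C'$ for the images of $a_i^+$ and $c^+$. The equivariant maps
\[
(a_1^+,\dots,a_k^+)\mapsto(a_1',\dots,a_k'),\qquad(a_i^+,c^+)\mapsto(a_i',c',g_i(a_i\cdot c))
\]
send $s^+$ and $r_i^+$ onto orbits $s'$ and $r_i'$ of $M'$. By (C2) it remains to check that
\[
(y_1,\dots,y_k)\in R\iff\exists a_1'\dots a_k'\,c'\;\Big(s'(a_1',\dots,a_k')\wedge\bigwedge_i r_i'(a_i',c',y_i)\Big).
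\]
Given a tuple in $R$, choose $x_i\in p_i$ with $g_i(x_i)=y_i$, apply Proposition \ref{share}, lift the witnesses by the claim, and take their images in $M'$. Conversely, suppose that $a_i'$ and $c'$ are as on the right, and let $a_i\in A_i$ and $c\in C$ be their images. By equivariance $(a_1,\dots,a_k)\in s$, $(a_i,c)\in r_i$ and $y_i=g_i(a_i\cdot c)$. Hence $\theta$ holds of the first coordinates of the tuples $a_i\cdot c$, and these are the elements $f_i(y_i)$.
\end{proof}

\begin{defin}
Let $X\subseteq M$ be definable. A \textbf{coding} of $X$ is an equivariant bijection $\iota$ from $X$ onto a type-definable subset $D$ of an imaginary sort of $M'$, such that the image of every definable relation on $X$ is relatively definable.
\end{defin}

\begin{lemma}\label{quotient}
Let $Q$ be a type-definable set of $M'$ and let $h\colon Q\to X$ be an equivariant surjection. Suppose that the preimage of every definable relation on $X$ is relatively definable. Then there is a coding $\iota$ of $X$ such that $\iota h$ is the restriction of a definable function.
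\end{lemma}

\begin{proof}
The relation $h(y)=h(z)$ is defined on $Q$ by a formula. By (C3) this formula defines an equivalence relation on a definable superset of $Q$, and only finitely many coordinates are involved. Let $D$ be the image of $Q$ in the quotient, and let $\iota(h(y))$ be the class of $y$. The images under $\iota$ of a definable relation and of its complement are type-definable by (C2), hence relatively definable by (C3).
\end{proof}

\begin{cor}\label{coding}
If $\Th(M)$ is a Peano theory then $M$ has a coding.
\end{cor}

\begin{proof}
Take $A$ and $C$ as in Proposition \ref{cover}, with covers $A'\to A$ and $C'\to C$. The composite $A'\times C'\to A\times C\to M$ satisfies the hypothesis of Lemma \ref{quotient}, by Proposition \ref{key}.
\end{proof}

For the rest of this section the matched pair is of kind (S). The next three statements do not assume that $\Th(M)$ is a Peano theory.

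\begin{lemma}\label{converse}
If $\iota\colon X\to D$ is a coding, then every relatively definable relation on $D$ is the image of a definable relation on $X$.
\end{lemma}

\begin{proof}
Suppose that two tuples from $D$ lie in the images of the same definable relations. Their preimages have the same type, so by (C1) and equivariance the tuples are conjugate. Hence they satisfy the same formulas in $M'$. By compactness each formula of $M'$ agrees on $D$ with a finite Boolean combination of such images.
\end{proof}

\begin{lemma}[``Diagonalization'']\label{diagonal}
Let $D$ be a type-definable subset of an imaginary sort $S$ of $M'$. Suppose that $D$ contains a definable element and that there is an injection $D\times D\to D$ with type-definable graph. Suppose also that there are sets $Z_0,Z_1,\ldots\subseteq S$ such that:
\begin{enumerate}
\item every orbit in $S$ meets some $Z_i$;
\item for each $i$ and each definable $\pi\colon S\to S$, the set $\pi(Z_i)\setminus D$ is type-definable over a countable set of parameters.
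\end{enumerate}
Then $D$ is definable.
\end{lemma}

\begin{proof}
By (C3) there are definable total functions $\langle\,,\rangle$, $\pi_0$ and $\pi_1$ on $S$ which extend the injection and the two components of its inverse. Using (C3) and (2), choose definable sets $U_0\supseteq U_1\supseteq\dots\supseteq D$ such that:
\begin{itemize}
\item $\pi_0\langle u,v\rangle=u$ and $\pi_1\langle u,v\rangle=v$ for $u,v\in U_0$;
\item $\langle u,v\rangle\in U_i$ for $u,v\in U_{i+1}$;
\item $U_i$ is disjoint from $\pi_0\pi_1^i(Z_i)\setminus D$.
\end{itemize}
If $D$ is not definable, we can pick $x_i\in U_i\setminus D$ for every $i$. For $d\in D$ the element
\[
w=\langle x_0,\langle x_1,\dots\langle x_n,d\rangle\dots\rangle\rangle
\]
satisfies $\pi_0\pi_1^i(w)=x_i$ for $i\leq n$. By saturation some $w$ satisfies this for all $i$. Every conjugate $w^*$ of $w$ then has $\pi_0\pi_1^i(w^*)\in U_i\setminus D$ for all $i$, and so lies in no $Z_i$. This contradicts (1).
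\end{proof}

\begin{prop}\label{biint}
Suppose that $M$ is one-sorted and has two definable elements and a definable injection $M\times M\to M$. Then every coding $\iota\colon M\to D$ is a bi-interpretation.
\end{prop}

\begin{proof}
Every real or imaginary element $y$ of $M'$ is fixed by $G_b=G_{\iota(b)}$ for some small tuple $b$ from $M$. So $y$ is definable from finitely many elements of $D$, and by pairing it is definable from one.

Let $S$ be the sort containing $D$, and let $Z_0,Z_1,\dots$ list the sets $g(D)$ with $g\colon S\to S$ definable. We have just seen that these sets cover $S$. For any such $g$, the relation $g(\iota(x))=\iota(z)$ is definable in $M$ by Lemma \ref{converse}. Hence $\{x : g(\iota(x))\notin D\}$ is definable in $M$. Its image under $g\iota$, which is $g(D)\setminus D$, is therefore type-definable. Thus Lemma \ref{diagonal} applies and $D$ is definable.

By Lemma \ref{converse} the definable relations on $M$ and on $D$ now correspond. Each sort of $M'$ is covered by images of definable partial functions on $D$. These images are definable, so finitely many suffice by compactness.
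\end{proof}

We can now prove our first main result.

\begin{theo}\label{main}
Let $\T$ be a Peano theory, let $\Tp$ be any theory, and let $F\colon\Mod(\T)\to\Mod(\Tp)$ be an equivalence. Then $\T$ and $\Tp$ are Morita equivalent, and $F$ is naturally isomorphic to the equivalence induced by a bi-interpretation.
\end{theo}

\begin{proof}
Take $(M,M')$ as in Proposition \ref{catpair}. Corollary \ref{coding} and Proposition \ref{biint} give an equivariant bi-interpretation $\iota\colon M\to D$. Let $\Phi\colon\Mod(\Tp)\to\Mod(\T)$ be the equivalence it induces.

A countable $N\prec M$ is the set of fixed points of $G_N$, and $D(N')$ is the set of fixed points of $G_{N'}$ in $D$. Hence $\iota(N)=D(N')$. Thus for any countable $N\models\T$ and any embedding $N\to M$, the map $\iota$ induces an isomorphism $N\to\Phi F(N)$. It does not depend on the embedding, since any two embeddings are conjugate and $\iota$ is equivariant. It is therefore natural in $N$. Every model is the directed colimit of its countable elementary submodels, and equivalences preserve colimits. So $\Phi F$ is naturally isomorphic to the identity.
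\end{proof}

\section{Automorphism groups}\label{groups}

Between models of Peano theories a bi-interpretation can be improved to an isomorphism. This observation is due to Visser \cite{Visser}; we include the short proof.

\begin{lemma}\label{solid}
Let $\iota\colon M\to D$ be an equivariant bi-interpretation in a matched pair of models of Peano theories. Then there is an equivariant bijection $M\to M'$ which preserves $+$ and $\times$ and under which the definable relations correspond.
\end{lemma}

\begin{proof}
Transport the operations of $M$ to $D$. By recursion in $M'$ define $e\colon M'\to D$ by $e(0)=0^D$ and $e(n+1)=e(n)+^D1^D$. By induction in $M'$, the map $e$ is injective and preserves $+$ and $\times$. The set $\iota^{-1}e(M')$ is definable in $M$, contains $0$ and is closed under successor. So it is all of $M$, and $e^{-1}\iota$ is the required map.
\end{proof}

\begin{theo}\label{saturated}
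Let $M$ and $M'$ be one-sorted saturated structures of uncountable cardinality $\lambda=\lambda^{<\lambda}$, and suppose that $\Th(M)$ is a Peano theory. Then every abstract isomorphism $\Aut(M)\to\Aut(M')$ is induced by a bi-interpretation. If $M$ and $M'$ are both models of $\PA$ in the usual signature, it is induced by an isomorphism $M\to M'$.
\end{theo}

\begin{proof}
By the theorem of Lascar and Shelah \cite{LS}, a subgroup of index at most $\lambda$ in the automorphism group of such a structure contains the stabilizer of a tuple of length less than $\lambda$. The stabilizer of such a tuple has index at most $\lambda^{<\lambda}=\lambda$. Hence the isomorphism makes $(M,M')$ a matched pair of kind (S) with $\kappa=\lambda$. Apply Corollary \ref{coding}, Proposition \ref{biint} and Lemma \ref{solid}.
\end{proof}

For countable models we replace Proposition \ref{biint} by an argument which uses codings in both directions.

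\begin{theo}\label{countable}
Let $M$ and $M'$ be countable arithmetically saturated models of $\PA$. Then every abstract isomorphism $\Aut(M)\to\Aut(M')$ has the form $g\mapsto fgf^{-1}$ for an isomorphism $f\colon M\to M'$.
\end{theo}

\begin{proof}
By Lascar's theorem \cite{Lascar94}, a subgroup of countable index in the automorphism group of such a model contains the stabilizer of a finite tuple. Hence the isomorphism makes $(M,M')$ a matched pair of kind (A). Apply Corollary \ref{coding} on both sides, replacing each equivalence class by its least member. We obtain codings
\[
\iota\colon M\to D\subseteq M',\qquad\iota'\colon M'\to D'\subseteq M.
\]

We claim that $j=\iota'\iota\colon M\to M$ is definable. By (C3), a coding carries each definable function to the restriction of a definable function. Using this twice, we find a definable $H$ with $j(a\cdot c)=H(j(a),j(c))$ for all $a$ and $c$. Since $j$ is equivariant, $j(a)$ is fixed by $G_a$, and so by (C1) the map $j$ agrees on each orbit with a definable function. Take $A$ and $C$ as in Proposition \ref{cover}. Then there is a definable $u$ with $j(a\cdot c)=u(a,c)$ on $A\times C$, and the graph of $j$ is
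\[
\{(a\cdot c,\,u(a,c)) : a\in A,\ c\in C\}.
\]
This set is type-definable, so the claim follows from (C3).

If $Z$ is a definable relation on $M'$, then $Z=(\iota')^{-1}(Z^*)$ for a definable relation $Z^*$ on $M$. Hence $\iota^{-1}(Z)=j^{-1}(Z^*)$ is definable. By symmetry, preimages of definable relations under $\iota'$ are definable. In particular $D=(\iota')^{-1}(j(M))$ is definable. Again by symmetry, $\iota\iota'$ is a definable injection of $M'$ into $D$. Thus $\iota$ is a bi-interpretation, and Lemma \ref{solid} supplies an equivariant isomorphism $f$.
\end{proof}

\section{Generalizations}\label{gen}

We now turn to set theory. Let $\T$ be a complete one-sorted extension of $\ZFC$, with Separation and Replacement for all formulas of its signature. Let $F\colon\Mod(\T)\to\Mod(\Tp)$ be an equivalence, and take $(M,M')$ and $N\mapsto N'$ as in Proposition \ref{catpair}. We identify a set $X\in M$ with the collection of its members in $M$. Lemma \ref{deftype} is no longer available, so we code one set at a time and then glue the codings together.

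Fix a countable $N\prec M$. Naming the elements of $N$ and $N'$ gives a matched pair with group $G_N$, and we say ``over $N$'' when working in this pair. An orbit of single elements over $N$ is \emph{bounded} if it is contained in some $X\in N$.

\begin{lemma}\label{local}
The following hold over $N$.
\begin{enumerate}
\item Every bounded orbit is in equivariant bijection with an orbit of $M'$.
\item The conclusion of Proposition \ref{key} holds when each $f_i$ is a bijection onto a bounded orbit.
\item For each non-empty $X\in N$ there are bounded orbits $A$ and $C$ with $X=\{a\cdot c : a\in A,\ c\in C\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Choice and Collection, for each $X\in N$ and each formula $\phi(x,y)$ over $N$ there is a function $f\in N$ such that $\exists y\,\phi(x,y)$ implies $\phi(x,f(x))$ for all $x\in X$. We use these functions in place of least witnesses.

For (1), let $x\in X\in N$. By the Tarski--Vaught test the set $N(x)$ of values at $x$ of functions in $N$ is a countable elementary submodel. Its pointwise stabilizer is $G_N\cap G_x$, which is therefore also the stabilizer of an enumeration of $N(x)'$.

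Next we prove Lemma \ref{finite} over $N$ when $\theta$ implies that all its variables lie in $X$. In its proof replace $\{0,\dots,n\}$ by a finite set $R\subseteq X$ in the sense of $M$. Choose the ordering of $E$ and the pair $(L,\rho)$ by a function of $R$ belonging to $N$. Let $\mathcal U\in N$ be, in the sense of $M$, an ultrafilter on the finite subsets of $X$ which contains $\{R : x\in R\}$ for every $x\in X$. The value of $\chi_i(x)$ for $\mathcal U$-almost all $R$ is a function of $x$ definable over $N$, and $\tp_\Delta(a_1,\dots,a_k)$ is $\mathcal U$-almost constant. Given a solution of $\theta$, choose $R$ in the intersection of the finitely many relevant members of $\mathcal U$. This replaces the appeal to Lemma \ref{deftype}.

The witnesses obtained in this way satisfy $a_i\in X^{<\omega}\setminus\{\varnothing\}$ and $c\in\omega$, and we add these conditions to $\Xi$. The proof of Proposition \ref{cover} now gives (3), and Proposition \ref{share} holds for bounded orbits. For (2), repeat the proof of Proposition \ref{key} with $g_i=f_i^{-1}$. The orbits $A_i$ and $C$ occurring there are bounded, so the functions of the first paragraph supply the witnesses $b_i$ and $d$.
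\end{proof}

Let $\alpha\in N$ be a limit ordinal. Choose $A$ and $C$ as in (3) for $X=V_\alpha$, and copies $A'$ and $C'$ of them as in (1). By (2) and Lemma \ref{quotient}, the map $A'\times C'\to V_\alpha$ yields a coding of $V_\alpha$ over $N$. We call a coding obtained in this way a \emph{chart} over $N$.

\begin{lemma}\label{compatible}
Let $\iota_1\colon V_\alpha\to D_1$ and $\iota_2\colon V_\beta\to D_2$ be charts over $N_1$ and $N_2$, where $N_1\subseteq N_2$ and $\alpha\leq\beta$. Then the graph of $\iota_2\iota_1^{-1}$ is type-definable over $N_2'$.
\end{lemma}

\begin{proof}
Let $A_i$ and $C_i$ be the orbits used to construct $\iota_i$. For all formulas $\phi$ in the type $A_1$ and $\psi$ in the type $C_1$ we have
\[
M\models\forall x\in V_\alpha\,\exists a\,\exists c\,(\phi(a)\wedge\psi(c)\wedge a\cdot c=x).\tag{$\dagger$}
\]
Expand $N_1$ by predicates recording, for each formula, the parameters for which it belongs to $A_1$ or to $C_1$. Embed $N_2$ elementarily over $N_1$ in the reduct of an elementary extension of this expansion. The predicates then define complete types $A^*$ and $C^*$ over $N_2$ which extend $A_1$ and $C_1$ and still satisfy $(\dagger)$. By saturation, every element of $V_\alpha$ is $a\cdot c$ for some $a\in A^*$ and $c\in C^*$.

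The images of $A^*$ and $C^*$ in $A_1'$ and $C_1'$ are orbits over $N_2$. Apply Lemma \ref{local}(2) over $N_2$ to these two orbits together with $A_2'$ and $C_2'$, and to the formula $a\cdot c=a_2\cdot c_2$. We obtain a type-definable set whose image under the two quotient maps is the required graph.
\end{proof}

\begin{lemma}\label{chartdef}
The image $D$ of a chart $\iota\colon V_\alpha\to D$ over $N$ is definable over $N'$.
\end{lemma}

\begin{proof}
By saturation there is a limit ordinal $\beta$ with $N\subseteq V_\beta$. Choose a chart $\iota_2\colon V_\beta\to D_2$ over some $N_2\supseteq N$. Let $S$ be the sort containing $D$, and let $Z_0,Z_1,\dots$ list the sets $g(D_2)$ where $g$ is a function into $S$ definable over $N_2'$. We apply Lemma \ref{diagonal} over $N$. The empty set and ordered pairs in $V_\alpha$ provide the required element and injection.

An element $w\in S$ is fixed by $G_b$ for some countable tuple $b$ from $M$. The type of $b$ over $N$ is finitely satisfiable in $N$, and hence is realized in $V_\beta$. So some $G_N$-conjugate of $w$ is definable from $N_2'$ and finitely many elements of $D_2$. By pairing it lies in some $Z_i$. This proves condition (1).

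For condition (2), let $g$ be definable over $N_2'$. By Lemma \ref{compatible} the map $\iota\iota_2^{-1}$ on $\iota_2(V_\alpha)$ is the restriction of a function definable over $N_2'$. So the relation $g(\iota_2(x))=\iota(z)$ on $V_\beta\times V_\alpha$ is definable over $N_2$, by Lemma \ref{converse}. As in the proof of Proposition \ref{biint}, it follows that $g(D_2)\setminus D$ is type-definable over $N_2'$.
\end{proof}

\begin{theo}\label{mainset}
Theorem \ref{main} also holds when $\T$ is a complete extension of $\ZFC$ as above.
\end{theo}

\begin{proof}
It suffices to construct a coding of $M$, since Proposition \ref{biint} and the proof of Theorem \ref{main} then apply unchanged.

Choose a limit ordinal $\alpha$ above all the definable ordinals. Every formula in $\tp(\alpha)$ holds of unboundedly many ordinals, since otherwise their supremum would be definable. So the conjugates of $\alpha$ are cofinal in the ordinals of $M$. Fix a chart of $V_\alpha$ over some $N$, and let $q$ be the $G$-orbit of an enumeration of $N'$. Since $G_{N'}=G_N$, translating by $G$ gives a well-defined chart $\iota_m\colon V_{\alpha_m}\to D_m$ for each $m\in q$. By Lemma \ref{chartdef} the set $D_m$ is definable uniformly in $m$, and so is the image in it of each definable relation of $M$. Thus $Q=\{(m,d) : m\in q,\ d\in D_m\}$ is type-definable, and $h(m,d)=\iota_m^{-1}(d)$ is an equivariant surjection $Q\to M$.

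Any finite number of these charts can be compared, by Lemma \ref{compatible}, with a single larger chart. The latter can be taken over a model $N_2$ such that $N_2$ and $N_2'$ contain any prescribed finite sets of parameters. By Lemma \ref{converse}, a relation among $D_{m_1},\dots,D_{m_k}$ is therefore definable with parameters in $M'$ if and only if the corresponding relation is definable with parameters in $M$.

This has two consequences. First, if $\alpha_{m_j}\leq\alpha_{m_i}$, then $\iota_{m_i}\iota_{m_j}^{-1}$ is an $\in$-isomorphism of $D_{m_j}$ onto a transitive subset of $D_{m_i}$, and it is definable with parameters. Second, any such isomorphism which is definable with parameters is of this form, by $\in$-induction in $M$.

Consequently $\theta(h(m_1,d_1),\dots,h(m_k,d_k))$ holds if and only if, for some $i$, there are $\in$-isomorphisms of all the $D_{m_j}$ onto transitive subsets of $D_{m_i}$ which are definable with parameters and carry $(d_1,\dots,d_k)$ into the image of $\theta$. Once the formulas defining the isomorphisms are fixed, this is a first-order condition on the pairs $(m_j,d_j)$. So the preimages of $\theta$ and of $\neg\theta$ are both unions of relatively definable subsets of $Q^k$. By compactness they are relatively definable, and Lemma \ref{quotient} gives a coding of $M$.
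\end{proof}

Finally we remove the assumption of completeness. The connected components of $\Mod(\T)$ are the categories of models of the completions of $\T$. Applying Theorems \ref{main} and \ref{mainset} to each component, we get:

\begin{theo}\label{incomplete}
Let $\T$ be a one-sorted extension of $\PA$ or $\ZFC$ containing the axiom schemes for all of its formulas, and let $\Tp$ be any theory. Then $\Mod(\T)\simeq\Mod(\Tp)$ if and only if there is a bijection between the completions of $\T$ and those of $\Tp$ under which corresponding completions are Morita equivalent.
\end{theo}

One cannot conclude that $\T$ and $\Tp$ are themselves Morita equivalent. To see this, add to $\Th(\mathbb N,+,\times)$ a propositional theory whose Stone space is either the Cantor set or the Cantor set together with an isolated point. Both categories of models are disjoint unions of continuum many copies of the same category, but the two Boolean algebras of sentences are not isomorphic.

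\section{Applications and Implications}\label{appimp}

When the signature is fixed, the category of models determines the theory itself.

\begin{cor}\label{equal}
Let $\T$ and $\Tp$ both extend $\PA$ in the signature of arithmetic, or both extend $\ZFC$ in the signature $\{\in\}$. Then $\Mod(\T)\simeq\Mod(\Tp)$ if and only if $\T$ and $\Tp$ are logically equivalent.
\end{cor}

\begin{proof}
Bi-interpretable extensions of $\PA$ in its own signature are logically equivalent \cite{Visser}, and the same is true for $\mathsf{ZF}$ by a theorem of Enayat \cite{Enayat}. So by Theorems \ref{main} and \ref{mainset}, applied to each component, $\T$ and $\Tp$ have the same completions.
\end{proof}

\begin{exam}
The theories $\ZFC+\mathsf{CH}$ and $\ZFC+\neg\mathsf{CH}$ interpret one another. If they are consistent, their categories of models are nevertheless inequivalent. Indeed no component of one is equivalent to a component of the other.
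\end{exam}

\begin{exam}
For $X,Y\subseteq\mathbb N$, the theories of $(\mathbb N,+,\times,X)$ and $(\mathbb N,+,\times,Y)$ have equivalent categories of models if and only if each of $X$ and $Y$ is arithmetical in the other. This follows from the proof of Theorem \ref{main} and Lemma \ref{solid}.
\end{exam}

Taking $M'=M$ in Theorems \ref{saturated} and \ref{countable} gives a purely group-theoretic consequence.

\begin{cor}
Let $M\models\PA$ be countable and arithmetically saturated, or saturated of uncountable cardinality $\lambda=\lambda^{<\lambda}$. Then every automorphism of the abstract group $\Aut(M)$ is inner.
\end{cor}

For the complete theories considered here, the ultraproducts in Makkai's duality are already determined by the underlying category. By \cite{Tsem}, so is the classifying topos of the Morleyization, and with it the category of models in every Grothendieck topos. Our arguments use choice functions in an essential way, and we do not know whether Theorem \ref{mainset} holds for $\mathsf{ZF}$. Nor do we know whether Theorem \ref{countable} holds for all countable recursively saturated models. Arithmetical saturation enters its proof both through the small index property and through Lemma \ref{uniform}.

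\end{document}
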